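\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial\Omega}
\newcommand{\cl}{\overline}
\newcommand{\sm}{\smallsetminus}

\title{Determination of a potential from Dirichlet and Neumann data on complementary parts of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Calder\'on's problem when the Dirichlet data are supported on one part of a connected boundary and the Neumann data are measured only on the rest. A bounded potential is uniquely determined, in every dimension and for every such splitting, except when a plane curve is cut into two arcs. In that case uniqueness holds for $C^\infty$ potentials and fails for $C^m$ potentials, for every finite $m$.
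\end{abstract}

\section{Introduction}

This paper concerns a partial data version of Calder\'on's inverse problem \cite{c}. Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain, and let $q\in L^\infty(\Omega)$ be such that the problem
\[
-\Delta u+qu=0\quad\text{in }\Omega,\qquad u=f\quad\text{on }\bd
\]
is uniquely solvable. The Dirichlet-to-Neumann map is $\Lambda f=\partial_\nu u|_{\bd}$. Given open sets $\Gamma_D,\Gamma_N\subset\bd$, we wish to recover $q$ from the restrictions $\Lambda f|_{\Gamma_N}$, for $f$ supported in $\Gamma_D$. Our interest is in \emph{disjoint} sets, so that nothing is measured where the input is applied.

With full data, uniqueness for bounded potentials is known from \cite{su,nsu} when $n\ge3$ and from \cite{bu,biy} when $n=2$. The main partial data theorems require $\Gamma_D$ and $\Gamma_N$ to overlap. This is so for the front and back faces of Kenig, Sj\"ostrand and Uhlmann \cite{ksu}, and for the results with $\Gamma_D=\Gamma_N$, namely \cite{iuy1} in the plane and the recent preprints \cite{uw,o} in higher dimensions. For disjoint sets, Imanuvilov, Uhlmann and Yamamoto \cite{iuy2} proved uniqueness in the plane, for $C^{2,\alpha}$ potentials, when each set consists of two arcs and the four arcs alternate. Their arcs need not fill the boundary. Daud\'e, Kamran and Nicoleau \cite{dkn1,dkn2} found counterexamples for disjoint sets on cylinders. Among the open questions in their survey \cite{ks}, Kenig and Salo ask whether, in the plane, a bounded potential is determined for arbitrary disjoint $\Gamma_D,\Gamma_N$ whose closures cover $\bd$. For $n\ge3$ we know of no earlier result for such data and general potentials, even smooth ones.

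We settle this question in all dimensions for domains with connected boundary. The answer is positive with a single exception, that of two complementary arcs in the plane (Theorem \ref{t1}). There, uniqueness holds for $C^\infty$ potentials and fails at every finite order of smoothness (Theorem \ref{t2}). For smooth anisotropic conductivities the same data always determine the full Dirichlet-to-Neumann map (Theorem \ref{t3}).

A related problem for the wave equation, with disjoint sets whose closures meet, was solved by Lassas and Oksanen \cite{lo}. Their data contain all frequencies, whereas ours contain only one.

Our strategy comes from the work of Alessandrini and Di Cristo \cite{adc} on the stable determination of an inclusion. They regard the data as a function of the poles of two singular solutions, and they combine
\begin{enumerate}
\item[a)] quantitative unique continuation, applied to one pole at a time,
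\item[b)] the asymptotics of singular solutions as the two poles meet at an interface.
\end{enumerate}
Here the function of two poles is the difference $k(x,y)$ of two Dirichlet-to-Neumann kernels, and the interface is the one between $\Gamma_D$ and $\Gamma_N$. In contrast with \cite{adc}, there is no region where the two equations are known to agree, so $k$ has no evident continuation property. Using a), we show that on $\cl{\Gamma_D}$ it is nevertheless, locally and in each variable, the Neumann trace of a solution with zero Dirichlet data (Proposition \ref{pcont}). At the interface, the Taylor coefficients of this solution turn out to be singular solutions in the other variable (Proposition \ref{psharp}). Using b), we find that their poles are too weak for their zeros, so that they vanish.

Several other ingredients are borrowed. Singular solutions of high order were introduced in this subject by Alessandrini \cite{a}, and our local expansions are of the type due to Bers \cite{be}. The duality between unique continuation and the cost of approximation is used as in \cite{rs}. Proposition \ref{pcont} is akin to the cross theorems for separately analytic functions \cite{si}, and the continuation of a kernel attached to two different equations also occurs in \cite{o}. The counterexample uses the iterated Moutard transformation, see \cite{tt}.

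The hypotheses and the theorems are stated in Section 2. Section 3 derives the theorems from some auxiliary Propositions, which are proved in Section 4.

\section{The main results}

All functions are real valued. We make the following assumptions.
\begin{enumerate}
\item[(H1)] $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, and $\bd$ is connected and of class $C^\infty$.
\item[(H2)] $\Gamma_D,\Gamma_N$ are nonempty open subsets of $\bd$, and $\cl{\Gamma_D}\cup\cl{\Gamma_N}=\bd$.
\item[(H3)] For $j=1,2$, $L_j=-\operatorname{div}(\sigma_j\nabla\,\cdot\,)+q_j$, where $\sigma_j\in C^\infty(\cl\Omega)$ is a symmetric positive definite matrix, $q_j\in L^\infty(\Omega)$, and $0$ is not a Dirichlet eigenvalue of $L_j$.
\end{enumerate}
No regularity is required of $\Gamma_D$ and $\Gamma_N$. We write $N_ju=\sigma_j\nabla u\cdot\nu$ for the conormal derivative and $\Lambda_j$ for the corresponding Dirichlet-to-Neumann map. Equality of the data means that
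\begin{equation}\label{data}
\Lambda_1f=\Lambda_2f\quad\text{on }\Gamma_N,\qquad\text{for every }f\in C_c^\infty(\Gamma_D).
\end{equation}

\begin{definition}
The pair $(\Gamma_D,\Gamma_N)$ is \emph{exceptional} if $n=2$ and $\cl{\Gamma_D}$, $\cl{\Gamma_N}$ are two arcs which have only their endpoints in common.
\end{definition}

\begin{theorem}\label{t1}
Assume (H1)--(H3), with $\sigma_1=\sigma_2=I$, and \eqref{data}. If the pair $(\Gamma_D,\Gamma_N)$ is not exceptional, in particular if $n\ge3$, then $q_1=q_2$. For an exceptional pair the same conclusion holds if $q_1,q_2$ are $C^\infty$, up to the boundary, near one of the two endpoints.
\end{theorem}

\begin{theorem}\label{t2}
Assume (H1), (H2), and let the pair $(\Gamma_D,\Gamma_N)$ be exceptional. For every integer $m\ge0$ there exist $q_1\in C_c^\infty(\Omega)$ and $q_2\in C^m(\cl\Omega)$, $q_1\ne q_2$, such that (H3) and \eqref{data} hold with $\sigma_1=\sigma_2=I$.
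\end{theorem}

\begin{theorem}\label{t3}
Assume (H1)--(H3), with $q_1=q_2=0$, and \eqref{data}. Then $\Lambda_1=\Lambda_2$.
\end{theorem}

\begin{remark}
In Theorem \ref{t3}, scalar conductivities therefore coincide, by \cite{su,n}. For $n=2$, anisotropic ones coincide up to a diffeomorphism fixing the boundary, by \cite{alp}. The same follows for $n\ge3$ from the uniqueness theorem for smooth metrics in the preprint \cite{o}. None of our proofs depends on that preprint.
\end{remark}

\begin{remark}
The covering condition in (H2) cannot be dropped, however thin the gap. Let $\Omega$ be a ball and let $\cl{\Gamma_D},\cl{\Gamma_N}$ be disjoint spherical caps. A M\"obius map and the associated Kelvin transform reduce the problem to a half-space, with the caps given by $|z|\le a$ and $|z|\ge b$, $a<b$. Take $q=|z|^{-2}V(\log|z|)$, where $0\le V\in C_c^\infty(\log a,\log b)$ and $V\ne0$. Separation of variables expresses the Green function through those of $-d^2/dt^2+\kappa^2+V$ on $\R$, with $\kappa=l-1+n/2$, $l\ge1$. For $t,t'$ on opposite sides of the support of $V$, these equal $e^{-\kappa|t-t'|}$ divided by the Wronskian of the two Jost solutions. This Wronskian is invariant under translations of $V$, so small translations do not change the data.

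Connectedness in (H1) cannot be dropped either. In the shell $a<|z|<b$, reflecting $V$ does not change the data from one sphere to the other. This is the isospectral mechanism of \cite{dkn1}.
\end{remark}

\section{Proof of the Theorems}

We first fix the notation and state the auxiliary Propositions.

By an \emph{$L_j$-solution} in a relatively open set $O\subset\cl\Omega$ we always mean a locally $H^1$ function which solves $L_ju=0$ in $O\cap\Omega$ \emph{and vanishes on $O\cap\bd$}. It is locally $W^{2,p}$ for all finite $p$, hence $C^1$. We omit the index $j$ when it plays no role.

Near $x\in\bd$ we use boundary normal coordinates $z$ for the metric $\sigma_j^{-1}$, centered at $x$. In them $\Omega=\{z_n>0\}$, and $L_j$ is a positive multiple of an operator $-\operatorname{div}(\sigma\nabla\,\cdot\,)+q$ with $\sigma(0)=I$ and $\sigma^{in}=0$ for $i<n$. The bounds on these coordinates are uniform in $x$. We put $B_r(x)=\{|z|<r,\ z_n\ge0\}$, and we let $X^j_r(x)$ be the Hilbert space of square integrable $L_j$-solutions in $B_r(x)$. The odd reflection of such a solution satisfies an equation with Lipschitz leading coefficients. Hence the strong unique continuation theorem \cite{aks} gives two facts about a solution $u$ in a connected set.
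\begin{enumerate}
\item[(U1)] If $Nu=0$ on a nonempty open part of $\bd$, then $u=0$.
\item[(U2)] If $u$ vanishes to infinite order at a point of $\bd$, then $u=0$.
\end{enumerate}

A \emph{model} is a nonzero homogeneous harmonic function in $\{z_n>0\}$ which vanishes on $\{z_n=0,\ z\ne0\}$. It is either a polynomial $Q$ of degree $l\ge1$, or the Kelvin transform $|z|^{2-n-2l}Q$ of such a polynomial, which has degree $2-n-l$. Note that $\partial_nQ(z',0)$ is a nonzero polynomial. A model $H$ of degree $d$ is the \emph{leading term} of $u$ if $|u-H|+|z||\nabla(u-H)|=o(|z|^d)$ as $z\to0$.

\begin{proposition}\label{ploc}
Let $x\in\bd$.
\begin{enumerate}
\item[(i)] Let $u$ be locally $H^1$ in $B_r(x)\sm\{x\}$, with zero trace on $\bd\sm\{x\}$. Suppose that $u=O(|z|^s)$ for some $s\in\R$ and that $Lu=O(|z|^{\tau-2})$, where $\tau\notin\mathbb Z$. Then either $|u|+|z||\nabla u|=O(|z|^\tau)$, or $u$ has a leading term of degree less than $\tau$.
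\item[(ii)] Every polynomial model is the leading term of a solution near $x$.
\item[(iii)] For every integer $m\ge1$ there are $C,r_0>0$, independent of $x$, such that every solution in $B_r(x)$, $r\le r_0$, which is $O(|z|^m)$ satisfies
\[
|u(z)|\le C(|z|/r)^{m-1/2}\sup_{B_r(x)}|u|.
\]
\end{enumerate}
\end{proposition}

By (i) and (U2), a nonzero germ of a solution at $x$ has a polynomial leading term. We call its degree the \emph{order} of the germ, and we give the zero germ order $\infty$. By (i) and (ii), the germs of order greater than $m$ form a subspace of finite codimension, and this codimension equals $m$ when $n=2$.

\begin{definition}
An \emph{$L_j$-functional of degree at most $m$} at $x$ is a linear functional $\lambda$ on the germs of $L_j$-solutions at $x$ which vanishes on those of order greater than $m$. For $m\le0$ it is zero. If $G_j$ is the Dirichlet Green function of $L_j$, the associated \emph{singular solution} is
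\[
e_\lambda(z)=-\lambda\big(G_j(\cdot,z)\big),\qquad z\in\cl\Omega\sm\{x\}.
\]
\end{definition}

\begin{proposition}\label{psing}
A functional $\lambda$ of degree at most $m$ at $x$ is continuous on each $X_r(x)$, and $e_\lambda$ is a solution in $\cl\Omega\sm\{x\}$. If $\lambda\ne0$, then $e_\lambda$ has at $x$ a leading term of degree $2-n-l$, with $1\le l\le m$. We then say that it has a pole of order $l$.
\end{proposition}

Let $p_j(z,y)=-N_jG_j(z,\cdot)(y)$ be the Poisson kernel, so that
\begin{equation}\label{Ne}
N_je_\lambda(y)=\lambda\big(p_j(\cdot,y)\big).
\end{equation}
Off the diagonal, the kernel of $\Lambda_1-\Lambda_2$ is the continuous symmetric function
\[
k(x,y)=N_1p_1(\cdot,y)(x)-N_2p_2(\cdot,y)(x),\qquad x,y\in\bd,\quad x\ne y.
\]
All statements about $k$ refer to $x\neq y$. We write $k(\mu,y)$, $k(x,\mu')$ and $k(\mu,\mu')$ for its integrals against measures. By continuity, \eqref{data} gives
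\begin{equation}\label{kzero}
k=0\quad\text{on }\cl{\Gamma_D}\times\cl{\Gamma_N}.
\end{equation}
We call $x$ a \emph{cone point} of a set $F\subset\bd$ if, in local coordinates on $\bd$, $F$ contains an open truncated circular cone with vertex $x$. For $n=2$ this means an open arc ending at $x$.

\begin{proposition}\label{pcont}
Let $F\subset\bd$ be closed, and let $k=0$ on $F\times V$ for some nonempty open set $V\subset\bd$. Let $x_0$ be a cone point of $F$.
\begin{enumerate}
\item[(i)] For $j=1,2$ and $y\in\bd\sm\{x_0\}$ there is a unique germ $a^j(x_0,y)$ of an $L_j$-solution at $x_0$ such that
\[
N_ja^j(x_0,y)=k(\cdot,y)\quad\text{on $F$ near $x_0$}.
\]
\item[(ii)] Let $x_1\ne x_0$ be another cone point of $F$. For some $\rho>0$ there is a bounded bilinear form $\mathcal K$ on $X^1_\rho(x_0)^*\times X^2_\rho(x_1)^*$ such that $\mathcal K(\ell_x,\ell_y)=k(x,y)$ for $x,y\in F$ near $x_0,x_1$ respectively. Here $\ell_x$ is the functional $u\mapsto Nu(x)$.
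\end{enumerate}
\end{proposition}

Unless otherwise stated we take $F=\cl{\Gamma_D}$ and $V=\Gamma_N$. For a finite combination $f$ of Dirac masses we define $a^j(x_0,f)$ by linearity. A point is \emph{two-sided} if it is a cone point of both $\cl{\Gamma_D}$ and $\cl{\Gamma_N}$.

\begin{proposition}\label{psharp}
Assume $\sigma_1=\sigma_2=I$ and \eqref{kzero}. Let $\lambda$ be an $L_j$-functional of degree at most $m$ at a two-sided point $x_0$. There is a unique $L_{3-j}$-functional $\lambda^\sharp$ at $x_0$ such that
\begin{equation}\label{sharp}
\lambda\big(a^j(x_0,y)\big)=Ne_{\lambda^\sharp}(y)\qquad\text{for all }y\in F\sm\{x_0\},
\end{equation}
and it has degree at most $m-2$. If $\omega$ is an $L_{3-j}$-functional at another two-sided point, then
\begin{equation}\label{recip}
\omega(e_{\lambda^\sharp})=\omega^\sharp(e_\lambda).
\end{equation}
\end{proposition}

The last two Propositions concern the plane.

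\begin{proposition}\label{pplane}
Let $n=2$, $\sigma_1=\sigma_2=I$, and let $x_0,x_1\in\bd$ be distinct. There is $m_0$ such that, for $m\ge m_0$ and $j=1,2$, no $L_j$-solution in $\cl\Omega\sm\{x_0\}$ has both a pole of order less than $m$ at $x_0$ and order at least $m$ at $x_1$.
\end{proposition}

\begin{proposition}\label{pex}
Let $n=2$, let $x_0,x_1\in\bd$ be distinct, and let $M\ge1$. There is $q\in C_c^\infty(\Omega)$ such that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$, and some solution $e$ in $\cl\Omega\sm\{x_0\}$ has a pole of order $1$ at $x_0$ and order at least $M$ at $x_1$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t3}]
In Steps 1 to 5 we prove that $k\equiv0$.

\emph{Step 1. Continuation along the boundary.}
Proposition \ref{pcont}(i) and (U1) have the following consequence, for any $F$ as in that Proposition.
\begin{enumerate}
\item[(U3)] Let $O\subset F$ be open in $\bd$ and connected, and let $f$ be a finite combination of Dirac masses outside $O$. If $k(\cdot,f)$ vanishes on a nonempty open subset of $O$, then it vanishes on $O$.
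\end{enumerate}
Suppose that $k=0$ on $U\times\bd$ for some nonempty open set $U$. By the symmetry of $k$ we may take $F=\bd$, $V=U$, and apply (U3) with $f=\delta_y$ and $O=\bd\sm\{y\}$, which is connected. We get $k\equiv0$.

If the interiors of $\cl{\Gamma_D}$ and $\cl{\Gamma_N}$ meet, their intersection is such a set $U$, by (H2) and \eqref{kzero}. So we assume that they do not meet, and we replace $\Gamma_D,\Gamma_N$ by these interiors. Then $\bd$ is the disjoint union of $\Gamma_D$, $\Gamma_N$ and $\Sigma=\cl{\Gamma_D}\cap\cl{\Gamma_N}$, and $\Sigma\ne\emptyset$ by (H1). From now on $F=\cl{\Gamma_D}$. A small geodesic ball in $\Gamma_D$ which touches $\Sigma$ provides a cone point $x_*\in\Sigma$ of $F$.

\emph{Step 2. A sufficient condition.}
We claim that $k\equiv0$ as soon as
\begin{equation}\label{goal}
a^1(x_0,y)=0\quad\text{for all }y\in F\sm\{x_0\}
\end{equation}
holds at one cone point $x_0\in\Sigma$ of $F$. Let $I$ be the component of $\Gamma_D$ containing the cone. If $n\ge3$, then $I\sm\{y\}$ is connected, so (U3) gives $k=0$ on $I\times F$. If $n=2$, then $I$ is an arc ending at $x_0$, and (U3) gives $k(x,y)=0$ for $x\in I$, $y\in F$, unless $y$ lies in $I$ between $x_0$ and $x$. That case follows by symmetry. Together with \eqref{kzero}, this shows that $k=0$ on $I\times\bd$, and Step 1 applies.

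\emph{Step 3. Smooth coefficients.}
Suppose that the coefficients are $C^\infty$ near a cone point $x_0\in\Sigma$ of $F$, and let $y\in F\sm\{x_0\}$. The function $k(\cdot,y)$ is smooth near $x_0$ and vanishes on the open set $\Gamma_N$, whose closure contains $x_0$. So it vanishes to infinite order at $x_0$. Hence the conormal derivative of $a^1(x_0,y)$ vanishes to infinite order along a cone, and this germ cannot have a leading term. Thus \eqref{goal} holds. This gives $k\equiv0$ in Theorem \ref{t3} and in the exceptional case of Theorem \ref{t1}.

In the next two steps $\sigma_1=\sigma_2=I$ and the potentials are only bounded.

\emph{Step 4. Bounded potentials, $n\ge3$.}
We may assume that \eqref{goal} fails at $x_*$, so that $a=a^1(x_*,y_*)\ne0$ for some $y_*\in F$. By \eqref{kzero}, $Na=0$ on $\Sigma\cap W$, where $W$ is a small ball in $\bd$ around $x_*$. Let $\mathcal G$ be the set of two-sided points in $W$. We first show that $\mathcal G$ is nonempty and has no isolated points.

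Let $x\in\Sigma\cap W$, and let $Q$ be the leading term of $a$ at $x$. Around each direction in which $\partial_nQ(z',0)\ne0$ there is a truncated cone with vertex $x$ on which $Na\ne0$. This cone misses $\Sigma$, so it lies in $\Gamma_D$ or in $\Gamma_N$. Since these directions have full measure, $x\in\mathcal G$ whenever both $F$ and its complement $\Gamma_N$ have positive upper density at $x$.

Now let $O\subset W$ be open and connected, and let $O\cap F$ and $O\sm F$ have positive measure. Slide a small coordinate ball along a path in $O$ from a density point of one set to a density point of the other. We find a closed ball in $O$ of which $F$ occupies exactly half. Repeat this inside that ball, with radii tending to zero. At the common point of the balls both sets have positive upper density, so $O$ meets $\mathcal G$. We can take for $O$ the ball $W$, or a small punctured ball around a point of $\mathcal G$, which is connected because $n\ge3$. This proves both assertions.

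Suppose that the germs $a^j(x,y)$, with $x\in\mathcal G$, $y\in F\sm\{x\}$ and $j=1,2$, are not all zero. Let $m$ be the least of their orders, attained by $a^j(x_0,y_0)$. Choose a functional $\lambda$ of degree at most $m$ which does not vanish on this germ. By \eqref{sharp}, $\lambda^\sharp\ne0$. Hence $e=e_{\lambda^\sharp}$ has at $x_0$ a leading term
\[
H=|z|^{2-n-2l}Q,\qquad \deg Q=l\le m-2 .
\]
Let $\omega$ be an $L_{3-j}$-functional of degree at most $m-1$ at a point of $\mathcal G\sm\{x_0\}$. The minimality of $m$ gives $\omega^\sharp=0$, and then \eqref{recip} gives $\omega(e)=0$. So $e$ has order at least $m$ at every point of $\mathcal G\sm\{x_0\}$.

Take such points $x_i\to x_0$. In the coordinates centered at $x_0$ put $r_i=|x_i|$, and assume that $x_i/r_i\to\xi$. Proposition \ref{ploc}(iii), applied at $x_i$ with a radius comparable to $r_i$, gives
\[
r_i^{\,n+l-2}|e(r_iz)|\le C|z-x_i/r_i|^{m-1/2}\qquad\text{for }|z-x_i/r_i|<c,
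\]
where $C,c>0$ do not depend on $i$. In the limit, $|H(z)|\le C|z-\xi|^{m-1/2}$ near $\xi$. Thus the nonzero polynomial $Q$, of degree less than $m$, vanishes to order $m$ at $\xi$. This is impossible. Therefore \eqref{goal} holds at every point of $\mathcal G$.

\emph{Step 5. Bounded potentials, $n=2$.}
As the pair is not exceptional, $\Gamma_D$ has two distinct components $I$ and $J$. Let $x_0,x_1$ be the endpoints of $I$. We may assume that \eqref{goal} fails at both. Near each of them, $\Sigma$ is then contained in the zero set of $Na$ for a nonzero germ $a$. The leading term of $a$ shows that this zero is isolated. So $x_0,x_1$ are isolated in $\Sigma$, and hence two-sided.

Let $\mathcal F_m$ be the $m$-dimensional space of $L_1$-functionals of degree at most $m$ at $x_0$, and let $m\ge m_0$. By Propositions \ref{psing} and \ref{pplane}, the map $\lambda\mapsto e_\lambda$ is injective from $\mathcal F_{m-1}$ to the germs at $x_1$ modulo those of order at least $m$. Both spaces have dimension $m-1$, so it is bijective. Every element of $\mathcal F_m$ is therefore congruent, modulo $\mathcal F_{m-1}$, to a $\lambda$ for which $e_\lambda$ has order at least $m$ at $x_1$. By \eqref{recip}, $e_{\lambda^\sharp}$ also has order at least $m$ at $x_1$. Since $\lambda^\sharp$ has degree at most $m-2$, Proposition \ref{pplane} forces $\lambda^\sharp=0$.

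The map $\lambda\mapsto\lambda^\sharp$ is linear. By induction on $m$, the space
\[
\mathcal Y_0=\{e_{\lambda^\sharp}:\ \lambda\in\mathcal F_m,\ m\ge1\}
\]
is finite dimensional. It consists of $L_2$-solutions in $\cl\Omega\sm\{x_0\}$. Exchanging $x_0$ and $x_1$, we obtain a finite dimensional space $\mathcal Y_1$ of $L_2$-solutions in $\cl\Omega\sm\{x_1\}$.

Let $f$ be a finite combination of Dirac masses in $J$ which annihilates $N\mathcal Y_0$. By \eqref{sharp} and (U2), $a^1(x_0,f)=0$. By (U3), $k(\cdot,f)=0$ on $I$. Since $\mathcal Y_0$ is finite dimensional, it follows that for every $x\in I$ the function $k(x,\cdot)|_J$ is the Neumann trace of an element of $\mathcal Y_0$. In the same way, it is the Neumann trace of an element of $\mathcal Y_1$. These two elements coincide by (U1). So they have no pole, and they vanish by (H3). Hence $k=0$ on $I\times J$, and $a^1(x_0,y)=0$ for $y\in J$. Now \eqref{sharp} and (U1) give $\mathcal Y_0=\{0\}$, and then \eqref{sharp} and (U2) give \eqref{goal}.

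\emph{Step 6. Conclusion.}
We have shown that $\Lambda_1-\Lambda_2$ does not enlarge supports. In Theorem \ref{t3} it is a pseudodifferential operator of order one, hence a differential operator of order at most one. It is real and symmetric, so it has order zero. It annihilates the constants, so it vanishes.

In Theorem \ref{t1}, let $u_j$ solve $L_ju_j=0$ with Dirichlet data $f$. Then $L_1(u_1-u_2)=(q_2-q_1)u_2$, so that
\[
\|u_1-u_2\|_{H^2(\Omega)}\le C\|u_2\|_{L^2(\Omega)}\le C\|f\|_{L^2(\bd)}.
\]
Thus $\Lambda_1-\Lambda_2$ is compact on $L^2(\bd)$. A bounded operator on $L^2(\bd)$ which does not enlarge supports is a multiplication, and a compact multiplication is zero. So $\Lambda_1=\Lambda_2$. Finally, two bounded potentials with the same full Dirichlet-to-Neumann map coincide, by \cite{su,nsu} for $n\ge3$ and by \cite{biy} for $n=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
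We may assume that $\Gamma_D,\Gamma_N$ are the two open arcs with endpoints $x_0,x_1$. Put $l=m+3$, and take $q_1$ and $e$ from Proposition \ref{pex} with $M=2l+1$. The functionals of degree at most $l+1$ at $x_1$ form a space of dimension $l+1$, while order at least $l+1$ at $x_0$ amounts to $l$ linear conditions. So there is a nonzero solution $e'$ with a pole of order at most $l+1$ at $x_1$ and order at least $l+1$ at $x_0$. If $r$ is the distance to the endpoint under consideration, we have
\begin{equation}\label{sizes}
\begin{aligned}
e&=O(r^{-1}),& e'&=O(r^{l+1})&&\text{at }x_0,\\
e&=O(r^{2l+1}),& e'&=O(r^{-l-1})&&\text{at }x_1.
\end{aligned}
\end{equation}
By elliptic estimates, each derivative costs a factor $r^{-1}$, here and in the bounds below.

Let $f\in C_c^\infty(\Gamma_D)$, and let $u$ solve $\Delta u=q_1u$ with Dirichlet data $f$. Then $u=O(r)$ at both endpoints. Set $(u_1,u_2,u_3)=(u,e,e')$, and let $\mathcal J$ be the rotation by a right angle. Since $\Omega$ is simply connected, there are functions $W_{ab}$ with
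\[
\nabla W_{ab}=\mathcal J(u_a\nabla u_b-u_b\nabla u_a).
\]
Put $W=W_{23}$, $[a,b]=\mathcal J\nabla u_a\cdot\nabla u_b$ and $U=\sum u_1W_{23}$, where sums run over the cyclic permutations of $1,2,3$. Differentiation gives
\[
\nabla U=\sum W_{23}\nabla u_1,\qquad \Delta U=q_1U+2\sum u_1[2,3],\qquad \Delta W=-2[2,3].
\]
It follows that $W\Delta U-2\nabla W\cdot\nabla U+U\Delta W=q_1UW$. Where $W>0$, this is Moutard's identity
\[
\Delta\tilde u=q_2\tilde u,\qquad \tilde u=\frac UW=u+\frac{eW_{31}+e'W_{12}}{W},\qquad q_2=q_1-2\Delta\log W .
\]

We now fix the constants of integration. By \eqref{sizes}, $\nabla W=O(r^{l-1})$ at both endpoints, so $W\in C^{l-1}(\cl\Omega)$. Also $\nabla W=0$ on $\bd$, so $W$ has a constant boundary value. We choose this value large and independent of $f$. Then $W>0$, $q_2\in C^m(\cl\Omega)$, and $q_2$ is so close to $q_1$ that (H3) holds. If $q_2=q_1$, then $\log W$ would be harmonic, hence constant, and $e'$ would be a multiple of $e$. This is excluded by their behavior at $x_0$.

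The functions $W_{31}$ and $W_{12}$ are constant on $\Gamma_N$, and we choose both constants to be zero. A point at distance $r$ from an endpoint can be joined to $\Gamma_N$ by a path of length $O(r)$ which stays at distance comparable to $r$ from that endpoint. Integrating along this path and using \eqref{sizes}, we get $eW_{31}+e'W_{12}=O(r^{l+1})$. Thus $\tilde u\in C^2(\cl\Omega)$. Since $e$ and $e'$ vanish on both arcs, $\tilde u=f$ on $\bd$. On $\Gamma_N$ both factors of $eW_{31}$ and of $e'W_{12}$ vanish, so $\partial_\nu\tilde u=\partial_\nu u$ there. This is \eqref{data}.
\end{proof}

\section{Proofs of the auxiliary Propositions}

\begin{proof}[Proof of Proposition \ref{ploc}]
Fix $p>n$ and let $A=\{1/2<|z|<1,\ z_n>0\}$. For $s\notin\mathbb Z$ consider the spaces of functions on the half-space with norms
\[
\|u\|_{Y_s}=\sup_{t>0}t^{-s}\|u(t\,\cdot)\|_{W^{2,p}(A)},\qquad
\|h\|_{Z_s}=\sup_{t>0}t^{2-s}\|h(t\,\cdot)\|_{L^p(A)},
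\]
where the elements of $Y_s$ vanish on $\{z_n=0,\ z\ne0\}$. For $u\in Y_s$ we have $|u|+|z||\nabla u|\le C|z|^s\|u\|_{Y_s}$. It is classical that $\Delta:Y_s\to Z_s$ is an isomorphism. Indeed, injectivity follows by expansion in spherical harmonics. An inverse is given by the Green function of the half-space, after removing from its expansion the finitely many terms whose degree in $z$ lies between $0$ and $s$. We denote this inverse by $\Delta_s^{-1}$.

Write $L=-\Delta+T$. The second order coefficients of $T$ are $O(|z|)$ and the others are bounded. If we set them equal to zero for $|z|>r_s$, then $T:Y_s\to Z_s$ has norm $O(r_s)$. So for small $r_s$ the modified $L$ has a bounded inverse $L_s^{-1}:Z_s\to Y_s$, uniformly in $x$. Let $\chi_r$ be a standard cutoff, supported in $B_r$ and equal to one on $B_{r/2}$.

(i) We may assume that $s<\tau$ and $s\notin\m\mathbb Z$. By elliptic estimates $\chi_ru\in Y_s$, and hence $\Delta(\chi_ru)\in Z_{s'}$ with $s'=\min(s+1,\tau)$. The function $\chi_ru-\Delta_{s'}^{-1}\Delta(\chi_ru)$ is harmonic, has zero boundary values, and is bounded by $C(|z|^s+|z|^{s'})$. So it is either zero or a model of degree between $s$ and $s'$. In the second case it is the leading term of $u$. In the first case $\chi_ru\in Y_{s'}$, and we repeat the argument until $s'=\tau$.

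(ii) If the model $Q$ has degree $d$, then $\chi_rLQ\in Z_s$ for $s=d+1/2$. The required solution is $Q-L_s^{-1}(\chi_rLQ)$.

(iii) Let $s=m-1/2$ and $r\le r_s$. Then $\chi_ru\in Y_s$, and by the gradient estimate
\[
\|\chi_ru\|_{Y_s}\le C\|L(\chi_ru)\|_{Z_s}\le Cr^{-s}\sup_{B_r}|u|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{psing}]
By Proposition \ref{ploc}(iii), the elements of $X_r$ of order greater than $m$ form a closed subspace. It has finite codimension, so $\lambda$ is continuous. Outside $\cl{B_r}$, the map $z\mapsto G(\cdot,z)$ is a solution with values in $X_r$. As $r$ is arbitrary, $e_\lambda$ is a solution in $\cl\Omega\sm\{x\}$. For a germ $u$ and small $r$, Green's representation of $\chi_ru$ gives
\[
\lambda(u)=-\int_\Omega e_\lambda\,L(\chi_ru).
\]
Hence $\lambda\ne0$ implies $e_\lambda\ne0$.

Let $s=m+1/2$, and let $u$ be a bounded solution in $B_r$, $r\le r_s$. The function $\tilde u=\chi_ru-L_s^{-1}L(\chi_ru)$ is a solution in the fixed half-ball $B_{r_s}$, and it is bounded there by $Cr^{-s}\sup|u|$. The germ of $u-\tilde u$ has order greater than $m$. Therefore
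\[
|\lambda(u)|=|\lambda(\tilde u)|\le Cr^{-s}\sup_{B_r}|u|.
\]
We take $u=G(\cdot,z)$ and $r=|z|/2$, and use the bound $|G(w,z)|\le C|w-z|^{2-n-1/4}$, which also covers $n=2$. This gives $e_\lambda=O(|z|^{2-n-m-3/4})$. Now apply Proposition \ref{ploc}(i) with $\tau=1/2$. In the first alternative $e_\lambda\in H^1_0(\Omega)$, so $e_\lambda=0$ by (H3). In the second, $e_\lambda$ has a pole of order at most $m$.
\end{proof}

The proof of Proposition \ref{pcont} rests on two lemmas.

\begin{lemma}\label{lsmall}
(a) Let $O\subset\cl\Omega$ be relatively open and connected, let $V\subset O\cap\bd$ be nonempty and open, and let $E\subset O$ be compact. There are $C>0$ and $\theta\in(0,1)$ such that every bounded solution in $O$ satisfies
\[
\sup_E\,(|u|+|\nabla u|)\le C\big(\sup_V|Nu|\big)^\theta\big(\sup_O|u|\big)^{1-\theta}.
\]
(b) Let $x_0$ be a cone point of the closed set $F$, let $R$ be small, and put $F_R=F\cap\cl{B_{R/2}(x_0)}$. For every $\kappa>0$ there are $C>0$ and $\rho\in(0,R)$ such that
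\[
\|u\|_{X_\rho}\le\delta\|u\|_{X_R}+C\delta^{-\kappa}\sup_{F_R}|Nu|\qquad\text{for all }u\in X_R,\ \delta>0 .
\]
\end{lemma}

\begin{proof}
For a ball $E$ in $O\cap\Omega$, (a) is the interior H\"older stability estimate for the Cauchy problem \cite{arrv}. Points of $O\cap\bd$ are reached by odd reflection and the three spheres inequality, and the gradient is controlled by elliptic estimates. The constants depend only on the geometry, on the ellipticity and Lipschitz bounds of the leading coefficients, and on a bound for the potential \cite{arrv}.

For (b), let $\varepsilon=\sup_{F_R}|Nu|$ and $S(r)=\sup_{B_r}|u|$. We rescale $B_r$ to unit size and apply (a), taking for $V$ a fixed ball inside the cone. The rescaled coefficients obey uniform bounds. Hence
\[
S(r/2)\le C\varepsilon^\theta S(r)^{1-\theta}
\]
for all $r$ up to some $r_1\le R/2$, with $C$ and $\theta$ independent of $r$. Iterating $i$ times we obtain
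\[
S(2^{-i}r_1)\le C\varepsilon^{1-\eta}\|u\|_{X_R}^{\eta},\qquad \eta=(1-\theta)^i .
\]
Since $\varepsilon\le C\|u\|_{X_R}$, this remains true if $\eta$ is increased. For large $i$ we may thus take $\eta=\kappa/(1+\kappa)$, and Young's inequality gives (b).
\end{proof}

For a measure $\mu$ on $F_r$, let $\|\mu\|$ be its total variation and let $|\mu|_r$ be the norm of the functional $u\mapsto\int Nu\,d\mu$ on $X_r$. Note that $|\mu|_r\le C_r\|\mu\|$. The next lemma upgrades a H\"older bound to a linear one.

\begin{lemma}\label{lup}
In the setting of Lemma \ref{lsmall}(b), let $\theta\in(0,1)$. For every small $\rho$ there is $C$ with the following property. If a linear functional $\Phi$ on the measures on $F_R$ satisfies $|\Phi(\mu)|\le K|\mu|_R^\theta\|\mu\|^{1-\theta}$, then $|\Phi(\mu)|\le CK|\mu|_\rho$ for all measures $\mu$ on $F_\rho$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lsmall}(b) with $\kappa=\theta/2$; its conclusion persists when $\rho$ is decreased. Let $|\mu|_\rho\le1$. For each $i\ge0$, the functional defined by $\mu$ on $X_R$ is bounded by $2^{-i}\|u\|_{X_R}+C2^{\kappa i}\sup_{F_R}|Nu|$. The Hahn--Banach theorem in $X_R\oplus C(F_R)$ gives a measure $\mu_i$ on $F_R$ with
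\[
|\mu-\mu_i|_R\le2^{-i},\qquad\|\mu_i\|\le C2^{\kappa i}.
\]
Therefore $|\Phi(\mu_0)|\le CK$, $|\Phi(\mu_{i+1}-\mu_i)|\le CK2^{-i\theta/2}$, and $\Phi(\mu-\mu_i)\to0$. Summation gives $|\Phi(\mu)|\le CK$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pcont}]
Exchanging $L_1$ and $L_2$ only changes the sign of $k$, so we may take $j=1$. Shrink $V$ so that its closure misses $x_0$, and also $x_1$ in case (ii). Let $E\subset\bd\sm\{x_0\}$ be compact, and choose $R$ so small that $B_{3R}(x_0)$ misses $E\cup\cl V$. For a measure $\mu$ on $F_R$ put
\[
u_i(z)=\int p_i(z,x)\,d\mu(x),\qquad i=1,2 .
\]
This is an $L_i$-solution in the connected set $O=\cl\Omega\sm\cl{B_{2R}(x_0)}$. For $z\in O$ the functions $G_1(\cdot,z)$ are bounded in $X^1_R(x_0)$. Hence
\[
\sup_O|u_1|\le C|\mu|_R,\qquad \sup_O|u_2|\le C\|\mu\| ,
\]
where $|\mu|_R$ refers to $L_1$. The first bound gives $|N_1u_1|\le C|\mu|_R$ on $E\cup V$. Since $N_1u_1-N_2u_2=k(\mu,\cdot)$ vanishes on $V$, we also have $|N_2u_2|\le C|\mu|_R$ on $V$. Lemma \ref{lsmall}(a), applied to $u_2$, now yields
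\begin{equation}\label{holder}
|k(\mu,y)|\le C|\mu|_R^\theta\|\mu\|^{1-\theta}\qquad\text{for }y\in E .
\end{equation}
By Lemma \ref{lup}, $|k(\mu,y)|\le C|\mu|_\rho$ for all measures on $F_\rho$. By the Hahn--Banach and Riesz theorems there is $a\in X^1_\rho(x_0)$ with $k(\mu,y)=\int N_1a\,d\mu$ for all such measures. Its germ is unique by (U1). This proves (i).

For (ii), choose $R$ so small that \eqref{holder} holds at $x_0$ for $L_1$ with $E=\bd\cap\cl{B_R(x_1)}$, and at $x_1$ for $L_2$ with $E=\bd\cap\cl{B_R(x_0)}$. We may use the same $\theta$ in both. We integrate each estimate against a measure at the other point and take the geometric mean. This gives
\[
|k(\mu,\mu')|\le C\,|\mu|_R^{\theta/2}\|\mu\|^{1-\theta/2}\;|\mu'|_R^{\theta/2}\|\mu'\|^{1-\theta/2}
\]
for measures $\mu,\mu'$ on the sets $F_R$ at $x_0,x_1$ respectively. Lemma \ref{lup}, applied to one variable after the other, gives $|k(\mu,\mu')|\le C|\mu|_\rho|\mu'|_\rho$ for measures on the sets $F_\rho$. By (U1), the functionals defined by these measures are dense in the two dual spaces. So $k$ extends to the required form $\mathcal K$.
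\end{proof}

\begin{proof}[Proof of Proposition \ref{psharp}]
We may again take $j=1$, and $m\ge1$. Let $f$ be a finite combination of Dirac masses in $F\sm\{x_0\}$. Put $v_i=\int p_i(\cdot,y)\,df(y)$ and $w=v_1-v_2$. Near $x_0$ we have
\[
L_1w=(q_2-q_1)v_2,\qquad w|_{\bd}=0,\qquad Nw=k(\cdot,f).
\]
Suppose that $v_2$ has order at least $m-1$ at $x_0$. Then Proposition \ref{ploc}(i) applies to $w$ with $\tau=m+1/2$. A leading term of the bounded function $w$ would be a polynomial. But $Nw$ vanishes on a cone in $\cl{\Gamma_N}$, by \eqref{kzero}, so there is no leading term. Hence $k(\cdot,f)=O(|z|^{m-1/2})$. Restricting this bound to a cone in $F$, we see that $a^1(x_0,f)$ has order greater than $m$. Thus $\lambda(a^1(x_0,f))=0$.

Consequently $\lambda(a^1(x_0,f))$ depends only on the class of $v_2$ modulo the germs of order greater than $m-2$. So it equals $\lambda^\sharp(v_2)$ for some $L_2$-functional $\lambda^\sharp$ of degree at most $m-2$. By \eqref{Ne}, this is \eqref{sharp}. Uniqueness follows from (U1) and Proposition \ref{psing}.

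Let $\omega$ be based at $x_1$, and let $\mathcal K$ be the form of Proposition \ref{pcont}(ii). For $y\in F$ near $x_1$, the functional $\mathcal K(\cdot,\ell_y)$ is represented by an element of $X^1_\rho(x_0)$. Its Neumann trace on $F$ near $x_0$ is $k(\cdot,y)$, so its germ is $a^1(x_0,y)$. Hence $\mathcal K(\lambda,\ell_y)=Ne_{\lambda^\sharp}(y)$. By (U1), the element of $X^2_\rho(x_1)$ which represents $\mathcal K(\lambda,\cdot)$ is $e_{\lambda^\sharp}$. Thus $\mathcal K(\lambda,\omega)=\omega(e_{\lambda^\sharp})$. The same argument in the opposite order gives $\mathcal K(\lambda,\omega)=\lambda(e_{\omega^\sharp})$. Finally, by the symmetry of $G_1$,
\[
\lambda(e_{\omega^\sharp})=-(\lambda\otimes\omega^\sharp)(G_1)=\omega^\sharp(e_\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pplane}]
Map $\Omega$ conformally onto the strip $\{(t,\phi)\in\R\times(0,\pi)\}$, so that $|z-x_0|$ is comparable to $\exp(t)$ as $t\to-\infty$, and $|z-x_1|$ to $\exp(-t)$ as $t\to+\infty$. A solution $u$ as in the statement satisfies $|\Delta u|\le C|u|$ on the strip, with $C$ independent of $m$. For $s=m-1/2$, the function $v=\exp(st)u$ decays exponentially at both ends and belongs to $H^2\cap H^1_0$. Take the Fourier transform in $t$ and the sine series in $\phi$. The conjugated Laplacian has symbol $(i\xi-s)^2-l^2$, $l=1,2,\dots$, whose modulus is at least $|s-l|(s+l)\ge s/2$. Hence $\|v\|_{L^2}\le(2C/s)\|v\|_{L^2}$, and $v=0$ for large $m$.
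\end{proof}

\begin{proof}[Proof of Proposition \ref{pex}]
Let $G$ and $p$ be the Green function and the Poisson kernel of $-\Delta$. By Proposition \ref{psing}, no nonzero functional at $x_1$ annihilates all the germs $G(\cdot,z)$, $z\in\Omega$. So these span the germs at $x_1$ modulo those of order at least $M$. We can therefore choose finitely many distinct points $z_i\in\Omega$ and numbers $c_i\ne0$ such that
\[
p(\cdot,x_0)+\sum_ic_iG(\cdot,z_i)
\]
has order at least $M$ at $x_1$. On a small disc around $z_i$ this function has the sign of $c_i$. We modify it on a smaller disc so that it becomes smooth and keeps that sign, and we call the result $e$. Put $q=\Delta e/e$ on these discs and $q=0$ elsewhere. Then $q\in C_c^\infty(\Omega)$, and $e$ has the required behavior at $x_0$ and $x_1$.

Suppose that $0$ is a Dirichlet eigenvalue of $-\Delta+q$. Choose $0\le\chi\in C_c^\infty(\Omega)$, $\chi\ne0$, supported where $e>0$. Replace $e$ by $e+t\chi$, and $q$ by the corresponding potential $q_t$, which equals $\Delta(e+t\chi)/(e+t\chi)$ on the support of $\chi$. Then $\dot q_0=(\Delta\chi-q\chi)/e$. For every eigenfunction $\varphi$ with eigenvalue $0$,
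\[
\int_\Omega\dot q_0\,\varphi^2=\int_\Omega\chi\,(\Delta-q)\frac{\varphi^2}{e}=2\int_\Omega\chi\,e\,\Big|\nabla\frac\varphi e\Big|^2>0 .
\]
The inequality is strict because otherwise, by unique continuation, $\varphi$ would be a multiple of the unbounded function $e$. By first order perturbation theory, $0$ is not an eigenvalue of $-\Delta+q_t$ for small $t>0$.
\end{proof}

\end{document}
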